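\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\vn}[1]{\lVert#1\rVert}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Surface diffusion flow far from spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed embedded hypersurfaces of $\R^{n+1}$ moving by surface diffusion, with no assumption of smallness, symmetry or topology.
We begin by proving that Alexandrov's theorem is stable in $L^1$ in every dimension: sets of fixed volume and bounded perimeter whose mean curvature is $L^1$-close to a constant are close, in volume and in perimeter, to disjoint unions of equal balls.
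If only the gradient of the mean curvature is small in $L^1$, we show that the set is close to one bounded by finitely many disjoint round spheres, which may be nested and have different radii.
This leads to our main result: the region enclosed by any immortal embedded surface diffusion flow approaches this family in $L^1$ as $t\to\infty$.
For $n\le6$ every embedded initial hypersurface gives rise to such a flow after finitely many surgeries of arbitrarily small total volume.
We also determine the asymptotic shape of volume preserving flat mean curvature flows in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and let $f:M^n\times[0,T)\rightarrow\R^{n+1}$ be a smooth family of closed hypersurfaces $M_t=f(M,t)$, with unit normal $\nu$, mean curvature $H=\dv\nu$ and Laplace--Beltrami operator $\Delta$. We are concerned with the behaviour for large times of the surface diffusion flow
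\begin{equation}
\label{SD}
\frac{\partial}{\partial t}f=(\Delta H)\nu.
\end{equation}
Unless stated otherwise the $M_t$ are embedded, though not necessarily connected. We write $E_t$ for the region enclosed by $M_t$, that is, the set of points lying inside an odd number of its components, and take $\nu$ to point out of $E_t$. With $|\cdot|$ denoting Hausdorff measure of the appropriate dimension,
\begin{equation}
\label{diss}
\frac{d}{dt}|E_t|=0,\qquad \frac{d}{dt}|M_t|=-\int_{M_t}|\nabla H|^2d\mu.
\end{equation}
Call a set \emph{round} if it is the region enclosed by finitely many pairwise disjoint round spheres. By \eqref{diss} and Alexandrov's theorem \cite{Alex}, the boundaries of round sets are exactly the embedded stationary solutions of \eqref{SD}.

Wheeler \cite{W12} proved that a surface in $\R^3$ whose tracefree curvature $A^o$ is small in $L^2$ flows for all time and converges exponentially to a round sphere. He asked about the global behaviour of the flow when this quantity is large. Our main result describes it for embedded flows, in every dimension.

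\begin{thm}
\label{main}
Suppose $f:M^n\times[0,\infty)\rightarrow\R^{n+1}$ is an embedded surface diffusion flow. Then there are round sets $S_t$ with $|\partial S_t|\le|M_t|$ such that
\[
|E_t\sd S_t|\rightarrow0\quad\text{as }t\rightarrow\infty.
\]
Moreover, for all $\SA,\epsilon>0$ there is a $\tau=\tau(n,\SA,\epsilon)<\infty$ with the following property. For every embedded surface diffusion flow with $|M_0|\le\SA$, immortal or not, $E_t$ is within $\epsilon$ of a round set in $L^1$ outside a set of times of measure at most $\tau$.
\end{thm}

An embedded flow need not be immortal: it may touch itself \cite{MS00} or pinch off \cite{W26}. For $n\le6$ we can always reach the situation of Theorem \ref{main} by making small modifications at these singular times.

\begin{thm}
\label{surgery}
Let $n\le6$, let $M_0\subset\R^{n+1}$ be a smooth closed embedded hypersurface, and let $\delta>0$. There are finitely many times $0=t_0<\dots<t_m<t_{m+1}=\infty$ and bounded open sets $E_t$, $t\ge0$, with $\partial E_0=M_0$, such that on each $[t_i,t_{i+1})$ the boundaries $\partial E_t$ form a maximal embedded surface diffusion flow, smooth for $t>t_i$, the area $|\partial E_t|$ is nonincreasing on $[0,\infty)$, and
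\[
\sum_{i=1}^m\lim_{t\nearrow t_i}|E_t\sd E_{t_i}|\le\delta.
\]
In particular $E_t$ approaches the family of round sets as $t\rightarrow\infty$.
\end{thm}

Along times at which the dissipation in \eqref{diss} tends to zero we obtain more: the part of $M_t$ on which $H$ is bounded is asymptotic to a sum of spheres in the sense of varifolds (Theorem \ref{bubbling}). We do not prove that the centres and radii of $S_t$ converge, nor that the area of the part where $|H|\to\infty$ tends to zero. The surgeries in Theorem \ref{surgery} are not canonical.

All that \eqref{diss} provides is that $\nabla H$ is small at most times. It gives no bound for $H$ in any $L^p$ space and no uniform Poincar\'e inequality. We therefore cut $M_t$ along level sets of $H$, into pieces with almost constant mean curvature and short boundary. The first variation of such a piece differs from that of a constant mean curvature hypersurface by a measure of small mass, so we need Alexandrov's theorem to be stable under errors of this kind. For closed hypersurfaces our result reads as follows.

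\begin{thm}
\label{L1}
Let $E_k\subset\R^{n+1}$ be bounded open sets with $C^2$ boundary such that $|E_k|\to v>0$, $\sup_k|\partial E_k|<\infty$ and, for some $\lambda_k\in\R$,
\[
\int_{\partial E_k}|H-\lambda_k|\,d\mu\rightarrow0.
\]
Then, after passing to a subsequence, there are an integer $m\ge1$ and unions $S_k$ of $m$ disjoint balls of volume $v/m$ such that $|E_k\sd S_k|\to0$ and $|\partial E_k|-|\partial S_k|\to0$.
\end{thm}

Equation \eqref{SD} is due to Mullins \cite{Mul}. The expectation that it turns a solid body into a collection of round particles goes back to Nichols and Mullins \cite{NM,Nic}. The rigorous convergence results known to us for $n\ge2$ all start near an equilibrium. Besides \cite{W12} we mention Escher, Mayer and Simonett \cite{EMS} for spheres, and \cite{AFJM,DFM} for strictly stable periodic sets. Immortal solutions with arbitrary initial data were understood for plane curves, where they converge to multiply covered circles \cite{W22}.

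Earlier compactness theorems for almost constant mean curvature require more than Theorem \ref{L1} does. Ciraolo and Maggi \cite{CM} assume that $H-\lambda$ is small in $L^\infty$. Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN} allow $L^2$, given a positive lower bound for $H$. Delgadino and Maggi \cite{DM} allow convergence in distributions, but assume that no perimeter is lost in the limit. The closest result is that of Julin and Niinikoski \cite{JN}, which is quantitative and needs no side condition, but requires smallness in the critical space $L^n$. This is why their description of the asymptotics of volume preserving mean curvature flow is confined to $\R^2$ and $\R^3$. Theorem \ref{L1} gives the $L^1$ form of that description in all dimensions (Corollary \ref{vpmcf}).

Like \cite{DM,JN}, we ultimately rely on the proof of the Heintze--Karcher inequality by Montiel and Ros \cite{MR}. Two things stand in its way. Below the critical exponent $E_k$ may be riddled with small holes, so the distance to $\partial E_k$ carries no information. If instead one first passes to a varifold limit, sheets may collapse onto each other and their mean curvatures cancel. We avoid both problems by probing $E_k$ from inside with solutions of obstacle problems. The force that $\partial E_k$ exerts on the probe is controlled by the $L^1$ norm of $(\lambda-H)_+$, and the probe can be made to converge with multiplicity one, however many sheets $\partial E_k$ has. Obstacle problems of this kind appear in \cite{BM,BGT}, and one-sided minimisation was used to control multiplicity by White \cite{Wh}.

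The plan of the paper is the following. In Section 2 we study the obstacle problems and prove a Heintze--Karcher inequality which tolerates errors in $L^1$. In Section 3 we deduce Theorem \ref{L1}, a version of it for hypersurfaces with boundary, and a bubbling theorem for hypersurfaces on which $\nabla H$ is small. Section 4 contains the proofs of Theorems \ref{main} and \ref{surgery}, a criterion for smooth convergence in $\R^3$, and the application to volume preserving mean curvature flow.

\section{Obstacle estimates}

This section has two parts. We first attach to a sequence of almost mean convex sets an open set $U$, and use obstacle problems to show that $U$ is mean convex in the viscosity sense. We then prove a Heintze--Karcher inequality for $U$.

We follow \cite{Mag} for sets of finite perimeter, writing $P(F)$ for the perimeter, $P(F;\cdot)$ for the perimeter measure and $\partial^*F$ for the reduced boundary. Inclusions between such sets are understood up to null sets. The symbol $\HH^{n-1}_\infty$ denotes Hausdorff content. A varifold $W$ has weight $\vn{W}$ and first variation $\delta W$, and we say that it has mean curvature at most $h$ if $|\delta W(X)|\le h\int|X|\,d\vn{W}$ for all $X\in C^1_c$. We need three results of Allard \cite{All,Sim} on integral $n$-varifolds.

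\begin{itemize}
\item[(V1)] A sequence of integral varifolds with locally bounded mass and first variation subconverges to an integral varifold.
\item[(V2)] If $W$ is integral with mean curvature at most $h$, then $\vn{W}(B_\rho(x))\ge\omega_ne^{-h\rho}\rho^n$ for all $x\in\spt W$, and $\HH^n(\spt W)\le\vn{W}(\R^{n+1})$.
\item[(V3)] Suppose such varifolds have a common bound $h$, are supported in a fixed ball, and their weights converge to the area measure of a smooth closed embedded hypersurface. Then they are eventually multiplicity one normal graphs over it, converging in $C^1$.
\end{itemize}

Throughout this section $\lambda>0$ is fixed, and $E_k$ are sets of finite perimeter in a fixed ball with $E_k\to E$ in $L^1$ and $P(E_k)\to\SA<\infty$. We assume that there are compact sets $Z_k$ such that, near each point outside $Z_k$, the set $E_k$ agrees with the empty set, the whole space, or one side of a $C^2$ hypersurface. Writing $\Sigma_k$ for the union of these hypersurfaces, oriented by the outer normal, we assume finally that
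\begin{equation}
\label{hyp}
\HH^{n-1}_\infty(Z_k)+\int_{\Sigma_k}(\lambda-H)_+\,d\mu\rightarrow0.
\end{equation}

For a bounded measurable set $K$ let $\cp K$ be the infimum of $P(N)$ over bounded sets $N\supset K$. This is monotone and subadditive. We pass to a subsequence along which $\cp(B\setminus E_k)$ converges for every open ball $B$ with rational centre and radius, and define $U$ to be the union of those balls for which the limit is zero. Thus $U$ ignores small holes in $E_k$, but remembers thin walls. It has two basic properties.

\begin{itemize}
\item[(U1)] If $K\subset U$ is compact, there are sets $N_k\supset K\setminus E_k$ with $P(N_k)+|N_k|\to0$. In particular $|U\setminus E|=0$ and $U$ is bounded.
\item[(U2)] If $B$ is an open ball and, along a subsequence, there are sets $F_k\subset E_k$ with $P(F_k;B)+|B\setminus F_k|\to0$, then $B\subset U$.
\end{itemize}
The first follows from subadditivity and the isoperimetric inequality. For the second, given a rational ball $B'\Subset B$, Fubini's theorem provides balls $B_k$ with $B'\subset B_k\Subset B$ and $P(B_k\setminus F_k)\to0$.

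Given a bounded continuous function $g$ on $\R^{n+1}$, let $F_k$ minimise
\begin{equation}
\label{obst}
J(F)=P(F)-\int_Fg\,dx\qquad\text{among all }F\subset E_k.
\end{equation}
Minimisers exist by the direct method. Comparison with $\emptyset$ and with $F_k\setminus B_\rho(x)$ gives
\begin{equation}
\label{dens}
P(F_k)\le c,\qquad P(F_k;B_\rho(x))\le c\rho^n\quad\text{for }x\in\R^{n+1},\ \rho\le1,
\end{equation}
where $c$ does not depend on $k$. Our first estimate bounds the force exerted by the obstacle.

\begin{lem}
\label{force}
For every $X\in C^1_c(\R^{n+1}\setminus Z_k;\R^{n+1})$,
\[
\Big|\int_{\partial^*F_k}\big(\dv_{\partial^*F_k}X-gX\cdot\nu\big)\,d\mu\Big|\le\int_{\partial^*F_k\cap\Sigma_k}(g-H)_+|X|\,d\mu.
\]
\end{lem}
\begin{proof}
Using a partition of unity we may assume that $X$ is supported in a small ball. If the ball misses $\Sigma_k$, the flow of $X$ preserves the constraint and the left hand side vanishes. Otherwise we may assume that in this ball $E_k=\{r<0\}$, where the signed distance $r$ to $\Sigma_k$ is $C^2$. Let $F^t$ be the image of $F_k$ under the flow of $X$. Submodularity of the perimeter and the divergence theorem for $\nabla r$ give
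\[
P(F^t)-P(F^t\cap E_k)\ge P(F^t\cup E_k)-P(E_k)\ge\int_{F^t\setminus E_k}\Delta r\,dx.
\]
Since $J(F_k)\le J(F^t\cap E_k)$, it follows that
\begin{equation}
\label{force1}
J(F_k)-J(F^t)\le\int_{F^t\setminus E_k}(g-\Delta r)_+\,dx.
\end{equation}
The set $F^t\setminus E_k$ lies in $F^t\sd F_k$ and within distance $ct$ of $\Sigma_k$. For continuous $\varphi\ge0$, approximating $\chi_{F_k}$ strictly by smooth functions shows that
\[
\limsup_{t\searrow0}\frac1t\int_{F^t\sd F_k}\varphi\,dx\le\int_{\partial^*F_k}\varphi|X|\,d\mu.
\]
We use this with $\varphi=(g-\Delta r)_+\eta$, where the cutoff $\eta$ equals one near $\Sigma_k$. Divide \eqref{force1} by $t$, let $t\searrow0$, and then let $\eta$ decrease to $\chi_{\Sigma_k}$. As $\Delta r=H$ on $\Sigma_k$, this gives one of the two required inequalities. Replacing $X$ by $-X$ gives the other.
\end{proof}

\begin{prop}
\label{limit}
Along a subsequence $F_k\to F$ in $L^1$, and $\partial^*F_k$ converges to an integral varifold $W$ with $P(F;\cdot)\le\vn{W}$ and
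\begin{equation}
\label{limvar}
\Big|\delta W(X)-\int_{\partial^*F}gX\cdot\nu\,d\mu\Big|\le\int_{\R^{n+1}\setminus U}(g-\lambda)_+|X|\,d\vn{W}
\end{equation}
for all $X\in C^1_c(\R^{n+1};\R^{n+1})$. In particular $W$ has mean curvature at most $2\vn{g}_\infty$. The function $\chi_F$ is constant on each component of $\R^{n+1}\setminus\spt W$, and the components on which it equals one are contained in $U$.
\end{prop}
\begin{proof}
The limits $F$ and $W$ exist by \eqref{dens}, and $P(F;\cdot)\le\vn{W}$ by lower semicontinuity. The last sentence of the statement follows from this and (U2).

Cover $Z_k$ by finitely many balls whose radii satisfy $\sum_i\rho_i^{n-1}\to0$. Multiplying together cutoff functions for these balls and using \eqref{dens}, we obtain smooth $\zeta_k:\R^{n+1}\to[0,1]$ which vanish near $Z_k$ and satisfy
\begin{equation}
\label{cut}
\int_{\partial^*F_k}\big(|\nabla\zeta_k|+1-\zeta_k\big)\,d\mu\rightarrow0.
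\end{equation}
By Lemma \ref{force} and \eqref{hyp}, the first variation of $\partial^*F_k$ has bounded mass outside $Z_k$. By slicing, the integral varifolds $\partial^*F_k\cap\{\zeta_k>s_k\}$ have bounded first variation in $\R^{n+1}$ for suitable $s_k\in(0,\frac12)$. They also converge to $W$, so $W$ is integral by (V1).

We next show that the contact set disappears in $U$. Let $B\Subset U$ be a ball, take $N_k\supset B\setminus E_k$ as in (U1), and let $N_k^{(0)}$ be the set of points where $N_k$ has density zero. By minimality and \cite[Theorem 16.3]{Mag},
\[
P(F_k)\le P(F_k\setminus N_k)+o(1)\le P(F_k;N_k^{(0)})+P(N_k)+o(1).
\]
No point of $\Sigma_k\cap B$ belongs to $N_k^{(0)}$, and so $\HH^n(\partial^*F_k\cap\Sigma_k\cap B)\to0$. Any weak limit of the area measures of $\partial^*F_k\cap\Sigma_k$ is therefore at most $\vn{W}$ and vanishes on $U$. Now apply Lemma \ref{force} to $\zeta_kX$ and use $(g-H)_+\le(g-\lambda)_++(\lambda-H)_+$. By \eqref{hyp} and \eqref{cut}, the limit is \eqref{limvar}.
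\end{proof}

We make two choices of $g$. The first is a large constant. For $s>0$ let $K_s$ be the set of points of $\partial U$ which lie on the boundary of an open ball of radius $s$ contained in $U$.

\begin{lem}
\label{size}
We have $|E\sd U|=0$, and $\HH^n(K_s)\le\SA$ for every $s>0$.
\end{lem}
\begin{proof}
Take $g\equiv\Lambda>0$. The inequality $J(F_k)\le J(E_k)$ and (V2) give
\[
\HH^n(\spt W)+\Lambda|E\setminus F|\le\SA.
\]
Hence $|F\setminus U|=0$ by Proposition \ref{limit}, and $|E\setminus U|\le\SA/\Lambda$. Since $\Lambda$ is arbitrary, this and (U1) prove the first claim.

Let $B\Subset U$ be a ball of radius $\rho>(n+1)/\Lambda$, and put $B_k=B\setminus N_k\subset E_k$ with $N_k$ as in (U1). From $J(F_k)\le J(F_k\cup B_k)$ and submodularity we get $J(F_k\cap B_k)\le J(B_k)$, and in the limit $J(F\cap B)\le J(B)$. Every $G\subset B$ satisfies $P(G)\ge\frac{n+1}{\rho}|G|$, with equality for $G=B$. Thus $(\Lambda-\frac{n+1}\rho)|B\setminus F|\le0$, that is, $B\subset F$.

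For $\Lambda>(n+1)/s$ it follows that $F$ contains every ball of radius $s$ in $U$. A point of $K_s\setminus\spt W$ would then lie in a component of $\R^{n+1}\setminus\spt W$ on which $\chi_F=1$, and hence in $U$, which is impossible. So $K_s\subset\spt W$.
\end{proof}

Our second choice of $g$ gives the main estimate of this part.

\begin{prop}
\label{touch}
Let $p\notin U$. Suppose that, in Euclidean coordinates $y$ centred at $p$, the set $U$ contains all points near $p$ with $y_{n+1}<-\frac12\sum_{i=1}^n\kappa_iy_i^2$. Then $\sum_{i=1}^n\kappa_i\ge\lambda$.
\end{prop}
\begin{proof}
Assume that $\sum\kappa_i<\lambda$. Take a small, very oblate ellipsoid touching $\{y_{n+1}=0\}$ from below at the origin, and apply the map $y\mapsto y-\frac12\sum\kappa_iy_i^2\,e_{n+1}$. This produces a smooth bounded domain $G$ such that $p\in\partial G$, $\overline G\setminus U=\{p\}$, and the mean curvature of $\partial G$ at $p$ is less than $\lambda$.

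Let $r$ be the signed distance to $\partial G$, negative in $G$. The compact sets $\{|r|\le\rho\}\setminus U$ shrink to $\{p\}$ as $\rho\searrow0$. We may therefore fix $\rho>0$ such that $r$ is smooth on $\{|r|\le2\rho\}$ and $\Delta r\le\lambda-\rho$ on $\{|r|\le\rho\}\setminus U$. Let $\bar r$ be $r$ truncated at $\pm\rho$, and let $\xi$ be a smooth compactly supported vector field with $|\xi|\le1$ and $\xi=\nabla r$ on $\{|r|\le\rho\}$. For $0<\tau<\rho$ set
\[
g_\tau=\dv\xi+\tau-\bar r.
\]
Since $r\ge0$ outside $U$,
\begin{equation}
\label{gsmall}
g_\tau\le\lambda\quad\text{on }\{|r|\le\rho\}\setminus U.
\end{equation}
Let $F_\tau$ and $W_\tau$ be the limits given by Proposition \ref{limit} for $g=g_\tau$.

We first show that $W_\tau$ has a single sheet when $\tau$ is small. For $s>0$ the set $\{r\le-s\}$ is compact in $U$, so $\{r<-s\}\setminus N_k$ is admissible in \eqref{obst}, with $N_k$ as in (U1). Letting $k\to\infty$ and then $s\searrow0$, and using $P(G)=\int_G\dv\xi\,dx$, we find
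\[
\Big(\vn{W_\tau}(\R^{n+1})-\int_{F_\tau}\dv\xi\,dx\Big)+\int_{F_\tau\sd G}|\bar r|\,dx\le\tau\big(|F_\tau|-|G|\big)\le c\tau.
\]
The term in large brackets is nonnegative, because $|\xi|\le1$ and $P(F_\tau;\cdot)\le\vn{W_\tau}$. As $\tau\searrow0$ we conclude that $F_\tau\to G$ in $L^1$ and $\vn{W_\tau}(\R^{n+1})\to P(G)$, and hence that $\vn{W_\tau}\to P(G;\cdot)$. The mean curvatures of the $W_\tau$ are uniformly bounded. By (V3), for small $\tau$ the varifold $W_\tau$ is a multiplicity one normal graph $\Gamma$ over $\partial G$, which tends to $\partial G$ in $C^1$. As $\chi_{F_\tau}$ is constant on either side of $\Gamma$ and close to $\chi_G$, the set $F_\tau$ is the region enclosed by $\Gamma$. From \eqref{limvar} and \eqref{gsmall} we obtain
\[
\int_\Gamma\big(\dv_\Gamma X-g_\tau X\cdot\nu\big)\,d\mu=0\qquad\text{for all }X\in C^1_c.
\]

Take $X=\psi(r)\nabla r$ near $\Gamma$, where $\psi(r)=(\tau-r)_+^2$, and write $\theta=\nu\cdot\nabla r\in[\frac12,1]$. Since $D^2r(\nabla r,\cdot)=0$ we have $|D^2r(\nu,\nu)|\le c(1-\theta^2)$. Therefore
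\begin{align*}
0&=\int_\Gamma\Big(\psi'(1-\theta^2)+\psi\big[(1-\theta)\Delta r-D^2r(\nu,\nu)\big]-\theta(\tau-r)\psi\Big)d\mu\\
&\le\int_\Gamma(\psi'+c\psi)(1-\theta^2)\,d\mu-\frac12\int_\Gamma(\tau-r)_+^3\,d\mu,
\end{align*}
with $c$ independent of $\tau$. For small $\tau$ the function $\tau-r$ is small on $\Gamma$, so $\psi'+c\psi\le0$ there. It follows that $r\ge\tau$ on $\Gamma$. Then $p$ lies in the open region enclosed by $\Gamma$, which is contained in $U$ by Proposition \ref{limit}. This is a contradiction.
\end{proof}

We come to the second part of the section. With Lemma \ref{size} and Proposition \ref{touch} in hand we can run the argument of Montiel and Ros \cite{MR} on $U$. For other nonsmooth versions of that argument see \cite{DM,DKS,HS}.

\begin{thm}[Heintze--Karcher inequality]
\label{HK}
Under the assumptions of this section,
\[
(n+1)\lambda|E|\le n\SA.
\]
If equality holds, then $E$ is a finite union of disjoint balls of radius $R=n/\lambda$.
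\end{thm}
\begin{proof}
By Lemma \ref{size} we may replace $E$ by $U$. The function $d=\operatorname{dist}(\cdot,\R^{n+1}\setminus U)$ is locally semiconcave in $U$. Hence at almost every $x\in U$ it has a second order Taylor expansion, and $\nabla d$ is differentiable at $x$ relative to its domain. Call such points regular. At a regular point $x$ put $s=d(x)$ and $\nu=-\nabla d(x)$, and let $k_1,\dots,k_n\ge-1/s$ be the eigenvalues of $-D^2d(x)$ on $\nu^\perp$. The differential at $x$ of the nearest point projection $q=\operatorname{id}-d\nabla d$ has eigenvalues $b_i=1+sk_i$ on $\nu^\perp$.

Choose coordinates centred at $q(x)$ which diagonalise $D^2d(x)$ and in which $\nu=e_{n+1}$, and fix $a_i>k_i$. Given $y=(y',y_{n+1})\notin U$ near the origin, define $z\in\nu^\perp$ by $z_i=y_i/(1+sa_i)$. Then
\[
s-\frac12\sum_ia_iz_i^2\le d(x+z)\le|y-x-z|\le s+y_{n+1}+\frac{|y'-z|^2}{2(s+y_{n+1})},
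\]
and so $y_{n+1}\ge-\frac12\sum_i\big(\frac{a_i}{1+sa_i}+o(1)\big)y_i^2$ as $y\to0$. Proposition \ref{touch} gives $\sum_i\frac{a_i}{1+sa_i}\ge\lambda$. Letting $a_i\searrow k_i$, we find that all $b_i$ are positive and
\begin{equation}
\label{bi}
\frac1n\sum_i\frac1{b_i}\le1-\frac sR.
\end{equation}
Thus $s<R$, and $\prod_ib_i\ge(1-s/R)^{-n}$, with equality only if every $k_i$ equals $1/(R-s)$.

For almost every $s$ the level set $\{d=s\}$ is countably $n$-rectifiable and $\HH^n$-almost all of its points are regular. Since the $b_i$ are positive, these points can be divided into countably many disjoint measurable pieces on each of which $q$ is bi-Lipschitz. We claim that the images of two different pieces meet in an $\HH^n$-null set $O$. Each of the two pieces defines a Lipschitz unit vector field $p\mapsto(p-q^{-1}(p))/s$ on the rectifiable set $O$. These fields are different at every point and normal to $O$ almost everywhere, so their sum vanishes almost everywhere. But by \eqref{bi} each has tangential divergence $s^{-1}\sum_i(1-b_i^{-1})\ge\lambda>0$ almost everywhere on $O$. This proves the claim.

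The area formula and Lemma \ref{size} now give
\[
(1-s/R)^{-n}\,\HH^n(\{d=s\})\le\int_{\{d=s\}}\prod_ib_i\,d\HH^n\le\HH^n(K_s)\le\SA.
\]
Integrating over $s\in(0,R)$ we obtain $|U|\le R\SA/(n+1)$, which is the inequality.

Suppose that equality holds. Then $\HH^n(\{d=s\})=\SA(1-s/R)^n$ for almost every $s\in(0,R)$, and $k_i=1/(R-d)$ almost everywhere. The function $u=\frac12(R-d)^2$ is locally semiconvex in $U$. The absolutely continuous part of its distributional Hessian is the identity, and the singular part is nonnegative. For Lipschitz $\eta\ge0$ vanishing near zero,
\[
-\int_U\nabla u\cdot\nabla(\eta\circ d)\,dx=\SA\int_0^R\eta'(s)(R-s)(1-s/R)^n\,ds=(n+1)\int_U\eta\circ d\,dx.
\]
Hence the singular part vanishes and $D^2u$ is the identity in $U$. Since $|\nabla u|^2=2u$, on each component of $U$ we have $u=\frac12|x-x_0|^2$, that is, $d=R-|x-x_0|$, for some $x_0$. This component is therefore $B_R(x_0)$.
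\end{proof}

\section{Bubbling analysis}

Here we apply Theorem \ref{HK} first to hypersurfaces with short boundary and almost constant mean curvature, and then to closed hypersurfaces on which $\nabla H$ is small. For oriented hypersurfaces $\Sigma_k$ and oriented spheres $\partial B_{1,k},\dots,\partial B_{m,k}$ we write $\Sigma_k\sim\sum_i\partial B_{i,k}$ if
\[
\sup_\Phi\Big|\int_{\Sigma_k}\Phi(x,\nu)\,d\mu-\sum_i\int_{\partial B_{i,k}}\Phi(x,\nu)\,d\mu\Big|\rightarrow0,
\]
where the supremum is over $1$-Lipschitz functions $\Phi:\R^{n+1}\times S^n\to[-1,1]$. This is convergence of oriented varifolds with no loss of area, in a form which allows the spheres to drift apart. We use the Michael--Simon inequality \cite{MS} in the form
\begin{equation}
\label{MSS}
\Big(\int_\Sigma\varphi^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}\le c\int_\Sigma\big(|\nabla\varphi|+|H|\varphi\big)\,d\mu+c\int_{\partial\Sigma}\varphi\,d\HH^{n-1},\qquad\varphi\ge0.
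\end{equation}
We begin with two auxiliary results. The first will supply the sets $Z_k$.

\begin{lem}
\label{fill}
Let $\Gamma\subset\R^{n+1}$ be a closed oriented $C^1$ submanifold of dimension $n-1$, and let $Y$ be an area minimising integral current with boundary $\Gamma$. Then $Y$ has mass at most $c|\Gamma|^{n/(n-1)}$, and $\HH^{n-1}_\infty(\spt Y)\le c|\Gamma|$, where $c=c(n)$.
\end{lem}
\begin{proof}
The mass bound is the isoperimetric inequality for currents \cite{Sim}. For the second bound it suffices, by Vitali's covering lemma, to find for every $x\in\spt Y$ a radius $\rho$ with $|\Gamma\cap B_\rho(x)|>c_1\rho^{n-1}$, where $c_1=c_1(n)>0$. If $x\in\Gamma$ and $c_1<\omega_{n-1}$, any small radius will do.Suppose that $x\notin\Gamma$ and that there is no such radius. Let $y(\rho)^n$ be the mass of $Y$ in $B_\rho(x)$, which is positive. Minimality, slicing and the isoperimetric inequality give, for almost every $\rho$,
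\[
y^{n-1}\le c_0\big(ny^{n-1}y'+|\Gamma\cap B_\rho(x)|\big).
\]
Put $\beta=1/(4nc_0)$ and take $c_1\le\beta^{n-1}/(2c_0)$. For small $\rho$ the ball misses $\Gamma$, so $y\ge4\beta\rho$. Also $y'\ge2\beta$ for as long as $y\ge\beta\rho$. As $y$ is nondecreasing, it follows that $y\ge\beta\rho$ for all $\rho$, although $Y$ has finite mass.
\end{proof}

\begin{lem}
\label{interp}
Let $u\in BV(\R^{n+1})$ be integer valued with total variation at most $\SA$. If $0<\epsilon\le1$ and $|\int u\dv X\,dx|\le\epsilon\vn{X}_{C^1}$ for all $X\in C^1_c$, then $\vn{u}_1\le c(n,\SA)\epsilon^{1/(2n+2)}$.
\end{lem}
\begin{proof}
Let $u_\rho$ be the mollification of $u$ at scale $\rho=\sqrt\epsilon$. Then $\vn{u-u_\rho}_1\le\SA\rho$ and $\vn{\nabla u_\rho}_1\le c\epsilon/\rho=c\rho$. By the Sobolev inequality,
\[
|\{u\ne0\}|\le2\vn{u-u_\rho}_1+|\{|u_\rho|\ge\tfrac12\}|\le c\rho.
\]
Now use H\"older's inequality and $\vn{u}_{(n+1)/n}\le c\SA$.
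\end{proof}

\begin{thm}[Alexandrov's theorem with boundary]
\label{AB}
Let $\lambda\ge0$, and let $\Sigma_k\subset\R^{n+1}$ be compact embedded oriented $C^2$ hypersurfaces, possibly with boundary, such that
\[
\sup_k|\Sigma_k|<\infty,\qquad\int_{\Sigma_k}|H-\lambda|\,d\mu+|\partial\Sigma_k|\rightarrow0.
\]
If $\lambda=0$ then $|\Sigma_k|\to0$. If $\lambda>0$ then along a subsequence $\Sigma_k\sim\sum_{i=1}^m\partial B_{i,k}$, where $m\ge0$ and the $\partial B_{i,k}$ are outward oriented spheres of radius $n/\lambda$, not necessarily distinct.
\end{thm}
\begin{proof}
We first reduce to the case where all $\Sigma_k$ lie in a fixed ball. By (V1), any limit of translates of $\Sigma_k$ is an integral varifold of finite mass with mean curvature at most $\lambda$. By (V2), if it is not zero then it has compact support and mass at least $\omega_ne^{-\lambda}$. Passing to subsequences, we can therefore choose a maximal finite family of sequences $x_k^1,\dots,x_k^l$, with mutual distances tending to infinity, such that each $\Sigma_k-x_k^i$ has a nonzero limit. For $L$ large, maximality implies that $|\Sigma_k\cap Q|\to0$ uniformly over the unit lattice cubes $Q$ which are not contained in $\bigcup_iB_L(x_k^i)$. Applying \eqref{MSS} to a cutoff function for each cube and summing, we get $\sum_Q|\Sigma_k\cap Q|^{(n-1)/n}\le c$. So the area of $\Sigma_k$ outside these balls tends to zero.

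By the coarea formula we can now cut $\Sigma_k$ inside the annuli $B_{2L}(x_k^i)\setminus B_L(x_k^i)$ along submanifolds whose measure tends to zero. (To apply Sard's theorem, use functions which are smooth for a compatible smooth structure on $\Sigma_k$.) Each of the $l$ bounded pieces satisfies the hypotheses, and we treat them separately.

Assume then that $\Sigma_k$ lies in a fixed ball and that $|\Sigma_k|\to\SA$. Let $Y_k$ be the current of Lemma \ref{fill} for $\Gamma=\partial\Sigma_k$, and put $Z_k=\spt Y_k$; this lies in the same ball. The integral cycle $\Sigma_k-Y_k$ is the boundary of an integer valued function $w_k\in BV(\R^{n+1})$ supported in the ball. Outside $Z_k$ the function $w_k$ is locally constant away from $\Sigma_k$, and drops by one when we cross $\Sigma_k$ in the direction $\nu$. The first variation formula for the position vector gives
\begin{equation}
\label{mink}
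n|\Sigma_k|=\lambda\int_{\Sigma_k}x\cdot\nu\,d\mu+o(1)=(n+1)\lambda\int w_k\,dx+o(1).
\end{equation}
This settles the case $\lambda=0$, so let $\lambda>0$.

Pass to a subsequence such that $w_k\to w$ in $L^1$, and such that for each $j\ge1$ the perimeters of $E_k^j=\{w_k\ge j\}$ converge to some $\SA_j$. By the coarea formula and Lemma \ref{fill}, $\sum_{j\ge1}\SA_j\le\SA$. For each $j$ the sets $E_k^j$ satisfy the assumptions of Section 2, with limit $E^j=\{w\ge j\}$. By \eqref{mink} and Theorem \ref{HK},
\[
n\SA=(n+1)\lambda\int w\,dx\le(n+1)\lambda\sum_{j\ge1}|E^j|\le n\sum_{j\ge1}\SA_j\le n\SA.
\]
Equality holds throughout. Hence $w\ge0$, each $E^j$ is a finite union of disjoint balls of radius $n/\lambda$, and $\SA_j=P(E^j)$. So $w=\sum_{i=1}^m\chi_{B_i}$, where any two of the balls $B_i$ are disjoint or equal, and $\SA=\sum_i|\partial B_i|$ is the total variation of $w$. The vector measures $\nu\,d\mu$ on $\Sigma_k$ thus converge to $-Dw$ together with their masses. Reshetnyak's continuity theorem and the Arzel\`a--Ascoli theorem give $\Sigma_k\sim\sum_i\partial B_i$.
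\end{proof}

\begin{proof}[Proof of Theorem \ref{L1}]
For $X\in C^1_c$ we have
\[
\lambda_k\int_{E_k}\dv X\,dx=\int_{\partial E_k}\big(\dv_{\partial E_k}X-(H-\lambda_k)X\cdot\nu\big)\,d\mu=O(\vn{X}_{C^1}).
\]
If $|\lambda_k|\to\infty$ along a subsequence, Lemma \ref{interp} gives $v=0$. We may therefore assume that $\lambda_k\to\lambda$, and apply Theorem \ref{AB}, reversing the orientation if $\lambda<0$. The case $\lambda=0$ is excluded by the isoperimetric inequality. By Lemma \ref{interp},
\[
\Big\lVert\chi_{E_k}-\sgn(\lambda)\sum_{i=1}^m\chi_{B_{i,k}}\Big\rVert_1\rightarrow0.
\]
Hence $\lambda>0$, $m\ge1$, each ball has volume $v/m$, and the volumes of the pairwise intersections tend to zero. Moving the centres by $o(1)$ makes the balls disjoint. The convergence of the perimeters is contained in Theorem \ref{AB}.
\end{proof}

\begin{rmk}
The proof also applies if $\partial E_k$ is $C^2$ only outside a closed $\HH^{n-1}$-null set, provided that $P(E_k;B_\rho(x))\le c_k\rho^n$ for all balls. Indeed, as in \eqref{cut}, we may remove a neighbourhood of the singular set whose area and boundary measure are as small as we please.

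Convergence in $L^1$ cannot be weakened to convergence in distributions. For the regions enclosed by concentric spheres of radii $1$, $1+1/k$ and $1+2/k$ we have $(H-3n)\nu\,d\mu\rightharpoonup0$, and two thirds of the perimeter is lost in the limit.
\end{rmk}

Spheres coming from disjoint hypersurfaces cannot cross.

\begin{lem}
\label{cross}
Let $\Sigma_k$ and $\Sigma_k'$ satisfy the hypotheses and conclusion of Theorem \ref{AB} with constants $\lambda,\lambda'>0$, and suppose that $\Sigma_k\cap\Sigma_k'=\emptyset$. Take any two of the resulting sequences of balls, with radii $R$ and $R'$. Then every limit point $\ell$ of the distance between their centres satisfies $\ell\ge R+R'$ or $\ell\le|R-R'|$.
\end{lem}
\begin{proof}
We may pass to subsequences and, as in the proof of Theorem \ref{AB}, assume that both hypersurfaces lie in a fixed ball. That proof deals with two balls from the same family. In its notation, consider the sets
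\[
E_k=\{w_k\ge1\}\cup\{w_k'\ge1\}.
\]
As $\Sigma_k$ and $\Sigma_k'$ are compact and disjoint, these satisfy the assumptions of Section 2, with exceptional sets $Z_k\cup Z_k'$ and constant $\min\{\lambda,\lambda'\}$. Their limit $E$ is the union of the balls of both families. By (U2), the associated open set $U$ contains every point of $E$ which lies on none of the limit spheres.

Suppose that a ball $B$ of the first family and a ball $B'$ of the second are neither disjoint nor nested. Their boundaries meet transversally in an $(n-1)$-sphere. Distinct balls in the same family are disjoint, so we can choose $p\in\partial B\cap\partial B'$ such that no other ball meets a neighbourhood of $p$. We work in this neighbourhood.

Near a point of $\partial B\cap B'$ the set $U$ contains the exterior of $\overline B$, which has negative mean curvature. By Proposition \ref{touch} this point belongs to $U$. The same holds for $\partial B'\cap B$, so $U$ contains $B\cup B'$ near $p$. On the other hand $p\notin U$, because $|U\setminus E|=0$. Choose coordinates centred at $p$ in which the outer normals of $B$ and $B'$ at $p$ are $\pm\sin a\,e_1+\cos a\,e_{n+1}$, with $0<a<\pi/2$. There is a $c$ such that, for every $K$, the set $B\cup B'$ contains all points sufficiently near $p$ with
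\[
y_{n+1}<Ky_1^2-c(y_2^2+\dots+y_n^2).
\]
For large $K$ this contradicts Proposition \ref{touch}.
\end{proof}

We now cut closed hypersurfaces along level sets of the mean curvature.

\begin{lem}
\label{levels}
Let $M_k$ be smooth closed embedded oriented hypersurfaces such that $\int_{M_k}|\nabla H|\,d\mu\to0$, and let $\sigma_k$ be the image of the area measure of $M_k$ under $H$. Suppose that on an open set $I\subset\R$ the $\sigma_k$ converge weakly to a Radon measure $\sigma$. Then $\spt\sigma$ is a discrete subset of $I$ which does not contain zero. For $\lambda\in\spt\sigma$ there are compact hypersurfaces with boundary $\Sigma_k^\lambda\subset M_k$, disjoint for different $\lambda$, such that
\[
|\Sigma_k^\lambda|\rightarrow\sigma(\{\lambda\}),\qquad\sup_{\Sigma_k^\lambda}|H-\lambda|\le\frac{|\lambda|}2,\qquad\int_{\Sigma_k^\lambda}|H-\lambda|\,d\mu+|\partial\Sigma_k^\lambda|\rightarrow0.
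\]
\end{lem}
\begin{proof}
Let $\lambda\in\spt\sigma$, and let $\eta>0$ be so small that $I_\lambda=[\lambda-2\eta,\lambda+2\eta]\subset I$. By the coarea formula and Sard's theorem there are regular values $a_k\in(\lambda-2\eta,\lambda-\eta)$ and $b_k\in(\lambda+\eta,\lambda+2\eta)$ of $H$ such that $\Sigma_k^\lambda=\{a_k\le H\le b_k\}$ satisfies $|\partial\Sigma_k^\lambda|\to0$. Taking $\varphi\equiv1$ in \eqref{MSS},
\[
|\Sigma_k^\lambda|^{\frac{n-1}n}\le c(|\lambda|+2\eta)|\Sigma_k^\lambda|+o(1).
\]
As $\liminf|\Sigma_k^\lambda|>0$, it follows that $\sigma(I_\lambda)\ge(c(|\lambda|+2\eta))^{-n}$. Letting $\eta\searrow0$ we see that $\lambda\ne0$ and $\sigma(\{\lambda\})\ge(c|\lambda|)^{-n}$. Hence $\spt\sigma$ is discrete. Now fix $\eta=\eta(\lambda)\le|\lambda|/4$ so that the intervals $I_\lambda$ are pairwise disjoint. On $I_\lambda$ the measure $\sigma$ is a single atom at $\lambda$, and the remaining claims follow.
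\end{proof}

\begin{thm}[Bubbling Theorem]
\label{bubbling}
Let $M_k\subset\R^{n+1}$ be smooth closed embedded hypersurfaces enclosing regions $E_k$, and suppose that
\[
|M_k|\le\SA,\qquad\int_{M_k}|\nabla H|\,d\mu\rightarrow0.
\]
After passing to a subsequence, there are at most countably many numbers $\lambda_i\ne0$ and balls $B_{i,k}$ of radii $n/|\lambda_i|$, with $\sum_i|\partial B_{i,k}|\le\liminf|M_k|$, such that for every $\Lambda>0$ different from all the $|\lambda_i|$,
\begin{equation}
\label{bub}
M_k\cap\{|H|<\Lambda\}\sim\sum_{|\lambda_i|<\Lambda}\partial B_{i,k}.
\end{equation}
Here $\partial B_{i,k}$ is oriented so as to have mean curvature $\lambda_i$. Moreover, there are round sets $S_k$ with $|\partial S_k|\le|M_k|$ and $|E_k\sd S_k|\to0$.
\end{thm}
\begin{proof}
Apply Lemma \ref{levels} with $I=\R$, and then Theorem \ref{AB} to each $\Sigma_k^\lambda$, reversing the orientation when $\lambda<0$. A diagonal argument gives the balls and \eqref{bub}.

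It remains to show that the part of $M_k$ where $|H|$ is large encloses little volume. Fix $\Lambda$ as in the statement. Choose $\varphi\in C^1_c(\R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-\Lambda,\Lambda]$, whose support contains no $\lambda_i$ with $|\lambda_i|>\Lambda$. The function $\psi(s)=(1-\varphi(s))/s$ has bounded derivative, and $|\psi|\le1/\Lambda$. The first variation formula for $\psi(H)X$ gives
\[
\int_{M_k}(1-\varphi(H))X\cdot\nu\,d\mu=\int_{M_k}\big(\psi(H)\dv_{M_k}X+\psi'(H)\nabla H\cdot X\big)\,d\mu.
\]
Together with \eqref{bub}, this shows that $u_k=\chi_{E_k}-\sum_{|\lambda_i|<\Lambda}\sgn(\lambda_i)\chi_{B_{i,k}}$ satisfies
\[
\Big|\int u_k\dv X\,dx\Big|\le\Big(\frac{c\SA}\Lambda+o(1)\Big)\vn{X}_{C^1}.
\]
The total variation of $u_k$ is at most $2\SA$. Given $\epsilon>0$, Lemma \ref{interp} therefore lets us choose $\Lambda$ such that $\vn{u_k}_1\le\epsilon$ for all large $k$.

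Number the balls with $|\lambda_i|<\Lambda$ as $B_{1,k},\dots,B_{m,k}$, in order of nonincreasing radius. The set $S_k'$ of points lying in an odd number of them agrees with $E_k$ wherever $u_k=0$, so $|E_k\sd S_k'|\le\epsilon$. Now reduce the radius of $B_{i,k}$ by $i\rho$, where $\rho>0$ is small and fixed. By Lemma \ref{cross}, for large $k$ the new spheres are pairwise disjoint. They enclose a round set $S_k$ with $|E_k\sd S_k|\le2\epsilon$ and $|\partial S_k|\le|M_k|$. A diagonal choice of $\epsilon$ finishes the proof.
\end{proof}

\section{Asymptotic behaviour}

We now return to the flow. Besides Theorem \ref{bubbling} we need only the following continuity estimate.

\begin{lem}
\label{cont}
For an embedded surface diffusion flow and $0\le t\le s<T$,
\[
|E_s\sd E_t|^4\le c(n)|M_0|^3(s-t)\big(|M_t|-|M_s|\big).
\]
\end{lem}
\begin{proof}
For smooth $\varphi$ we have $\frac{d}{dt}\int_{E_t}\varphi\,dx=-\int_{M_t}\nabla H\cdot\nabla\varphi\,d\mu$. By \eqref{diss}, the function $u=\chi_{E_s}-\chi_{E_t}$ satisfies
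\[
\Big|\int u\varphi\,dx\Big|\le\beta\vn{\nabla\varphi}_\infty,\qquad\beta^2=|M_0|(s-t)\big(|M_t|-|M_s|\big).
\]
Taking for $\varphi$ the mollification of $\sgn u$ at scale $\rho$ gives $\vn{u}_1\le2|M_0|\rho+c\beta/\rho$. Now optimise in $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Arguing by contradiction from Theorem \ref{bubbling}, we find for all $\SA,\epsilon>0$ a $\delta=\delta(n,\SA,\epsilon)>0$ with the following property. If $|M_t|\le\SA$ and $\int_{M_t}|\nabla H|\,d\mu\le\delta$, then there is a round set $S$ with $|\partial S|\le|M_t|$ and $|E_t\sd S|\le\epsilon$. At any time when $\int_{M_t}|\nabla H|\,d\mu>\delta$, the area decreases at a rate of at least $\delta^2/\SA$, by \eqref{diss}. Such times have total measure at most $\tau=\SA^2/\delta^2$. This is the second assertion.

Suppose now that $T=\infty$. For every sufficiently large $t$ there is an $s\in[t,t+1]$ with $\int_{M_s}|\nabla H|\,d\mu\le\delta$, and so a round set $S$ with $|E_s\sd S|\le\epsilon$ and $|\partial S|\le|M_s|\le|M_t|$. Since the area converges, Lemma \ref{cont} gives $|E_s\sd E_t|\le\epsilon$ for large $t$. As $\epsilon$ is arbitrary, the first assertion follows.
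\end{proof}

For the surgery we regularise by penalised minimisation. A set $F$ of finite volume is a \emph{$\Lambda$-minimiser} if $P(F)\le P(F')+\Lambda|F\sd F'|$ for all $F'$. We use three known results.

\begin{itemize}
\item[(S1)] If $n\le6$, a $\Lambda$-minimiser is bounded and its boundary is an embedded $C^{1,\alpha}$ hypersurface. For a sequence of $\Lambda$-minimisers with bounded perimeter, the boundaries have a bounded number of components, and these stay a definite distance apart. After translation each component subconverges in $C^{1,\beta}$, $\beta<\alpha$, to a closed embedded hypersurface. This is the density, compactness and regularity theory of \cite[Chapters 21, 26 and 28]{Mag}.
\item[(S2)] A closed embedded $C^{1,\alpha}$ hypersurface generates a unique surface diffusion flow for a short time, smooth for $t>0$. For $\beta<\alpha$ these solutions form a local semiflow in $C^{1,\beta}$, and at positive times they depend continuously on the initial data in $C^4$ \cite{LSS}.
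\item[(S3)] Round spheres are stable: a hypersurface sufficiently close to one in $C^{2,\beta}$ generates an immortal flow which remains close to it \cite{EMS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{surgery}]
Put $\Lambda=|M_0|/\delta$. Run the flow for as long as it remains smooth and embedded. If it stops at a finite time $t_i$, then by Lemma \ref{cont} the sets $E_t$ converge in $L^1$ as $t\nearrow t_i$ to a set $E^-$, and $P(E^-)\le\lim_{t\nearrow t_i}|\partial E_t|$. Let $E_{t_i}$ minimise $P(F)+\Lambda|F\sd E^-|$. By the triangle inequality it is a $\Lambda$-minimiser, so (S1) and (S2) allow us to restart the flow from its boundary. (If it is empty, it remains so.) Since
\[
P(E_{t_i})+\Lambda|E_{t_i}\sd E^-|\le P(E^-),
\]
the area does not increase, and the volumes $|E_{t_i}\sd E^-|$ add up to at most $|M_0|/\Lambda=\delta$.

Suppose that this procedure has to be carried out infinitely often. The area lost during $[t_i,t_{i+1})$ then tends to zero. By (S1), along a subsequence each component of $\partial E_{t_i}$ converges in $C^{1,\beta}$, after translation, and the components stay a definite distance apart. They evolve independently, so by (S2) the differences $t_{i+1}-t_i$ are bounded below along the subsequence. Again by (S2), the flow of each limit hypersurface has constant area for a short time. By \eqref{diss} and Alexandrov's theorem, each limit is a round sphere. For large $i$ in the subsequence, (S2) and (S3) now show that every component of $\partial E_{t_i}$ evolves for all time close to its sphere. The components never meet, so $t_{i+1}=\infty$, a contradiction. Theorem \ref{main} applies to the last piece of the flow.
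\end{proof}

For surfaces, combining our analysis with \cite{W12} shows that failure to converge smoothly to a sphere costs the Willmore energy of two spheres.

\begin{cor}
Let $f:M^2\times[0,\infty)\rightarrow\R^3$ be a surface diffusion flow of a closed connected surface, not assumed to be embedded. Either $M_t$ converges smoothly and exponentially to a round sphere, or for every $\epsilon>0$ the set of times at which $\frac14\int_MH^2d\mu\le8\pi-\epsilon$ has finite measure.
\end{cor}
\begin{proof}
Suppose this set has infinite measure. By \eqref{diss} it contains times $t_k$ at which $\int|\nabla H|\,d\mu\to0$. This integral and $\int H^2d\mu$ are both scale invariant. Let $M_k$ be $M_{t_k}$ rescaled to unit area; it is embedded by the Li--Yau inequality \cite{LY}. In Theorem \ref{bubbling} the part $\{|H|\ge\Lambda\}$ has area at most $32\pi/\Lambda^2$, and each sphere accounts for $16\pi$ of $\int H^2d\mu$. So there is exactly one sphere, with mean curvature $\lambda$ say, and $\int_{\{|H|\le\Lambda\}}H^2d\mu\to16\pi$ for each $\Lambda>|\lambda|$.

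We claim that
\begin{equation}
\label{bands}
\sup_{\Lambda\ge2|\lambda|}\int_{M_k\cap\{\Lambda\le|H|\le4\Lambda\}}H^2d\mu\rightarrow0.
\end{equation}
Otherwise the integral is bounded below along a subsequence with $\Lambda=\Lambda_k\to\infty$. Dilate by $\Lambda_k$, and apply Lemma \ref{levels} with $I=\R\setminus\{0\}$ and then Theorem \ref{AB}. This gives a second sphere, and $\liminf\int H^2d\mu\ge32\pi$, a contradiction.

For $j\ge1$ choose regular values $a_j\in[2^j|\lambda|,2^{j+1}|\lambda|]$ of $|H|$ such that the lengths $\ell_j$ of the level sets satisfy $\sum_ja_j\ell_j\le c\int|\nabla H|\,d\mu$. On $\Sigma_j=\{a_j\le|H|\le a_{j+1}\}$, \eqref{MSS} gives
\[
|\Sigma_j|^{1/2}\le c(\ell_j+\ell_{j+1})+c|\Sigma_j|^{1/2}\vn{H}_{L^2(\Sigma_j)}.
\]
By \eqref{bands} we can absorb the last term, so $\sum_j\vn{H}_{L^2(\Sigma_j)}\le c\int|\nabla H|\,d\mu\to0$. Hence $\frac14\int H^2d\mu\to4\pi$. Surfaces of positive genus have $\frac14\int H^2d\mu\ge2\pi^2$ \cite{MN}, so $M$ is a sphere, and by Gauss--Bonnet $\int|A^o|^2d\mu=\frac12\int H^2d\mu-8\pi\to0$. For large $k$ the main theorem of \cite{W12} applies from time $t_k$ onwards.
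\end{proof}

We finish with volume preserving mean curvature flow. Starting from a bounded set $E_0$ of finite perimeter and volume $v>0$, Mugnai, Seis and Spadaro \cite{MSS} constructed global \emph{flat flows} $E_t$ by minimising movements. We need the following properties, for which see \cite{MSS} and \cite[Section 4]{JN}. We have $|E_t|=v$ and $|E_t\sd E_s|\le c|t-s|^{1/2}$. For almost every $t$, the set $E_t$ is the $L^1$ limit, along a sequence $h\to0$, of bounded sets $E_t^h$ with $P(E_t^h)\le P(E_0)$. For $t\ge h$ these are almost minimisers of perimeter, whose boundaries are $C^2$ outside a closed set of dimension at most $n-7$, and there are numbers $\lambda^h(t)$ such that
\begin{equation}
\label{flat}
\int_h^\infty\int_{\partial^*E_t^h}\big(H-\lambda^h(t)\big)^2d\mu\,dt\le c,
\end{equation}
with $c$ independent of $h$.

\begin{cor}
\label{vpmcf}
For every volume preserving flat flow in $\R^{n+1}$ there is an integer $m\ge1$, and there are unions $S_t$ of $m$ disjoint balls of volume $v/m$, such that $|E_t\sd S_t|\to0$ as $t\to\infty$.
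\end{cor}
\begin{proof}
Let $\mathcal B_m$ be the family of unions of $m$ disjoint balls of volume $v/m$. By Fatou's lemma, the lower limit as $h\to0$ of the inner integral in \eqref{flat} is an integrable function of $t$. Given $t_k\to\infty$ we can therefore choose $s_k$ with $|s_k-t_k|\to0$, and then $h_k$, such that the sets $\tilde E_k=E^{h_k}_{s_k}$ satisfy $|\tilde E_k\sd E_{t_k}|\to0$ and $\int_{\partial^*\tilde E_k}|H-\lambda^{h_k}(s_k)|\,d\mu\to0$. By Theorem \ref{L1} and the remark after its proof, a subsequence of $E_{t_k}$ approaches some $\mathcal B_m$ whose members have perimeter at most $P(E_0)$. There are only finitely many such $m$, and $E_t$ approaches the union of these families as $t\to\infty$.

The families are at positive $L^1$ distance from each other. Otherwise, translating and passing to a limit, we would find a nonempty set which is a finite union of disjoint balls of radius $R$ for two different values of $R$. Since $t\mapsto E_t$ is continuous, $m$ is eventually constant.
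\end{proof}

\begin{thebibliography}{99}

\bibitem{AFJM} E. Acerbi, N. Fusco, V. Julin and M. Morini, Nonlinear stability results for the modified Mullins--Sekerka and the surface diffusion flow, J. Differential Geom. 113 (2019), 1--53.

\bibitem{Alex} A. D. Alexandrov, A characteristic property of spheres, Ann. Mat. Pura Appl. 58 (1962), 303--315.

\bibitem{All} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.

\bibitem{BGT} E. Barozzi, E. Gonzalez and I. Tamanini, The mean curvature of a set of finite perimeter, Proc. Amer. Math. Soc. 99 (1987), 313--316.

\bibitem{BM} E. Barozzi and U. Massari, Regularity of minimal boundaries with obstacles, Rend. Sem. Mat. Univ. Padova 66 (1982), 129--135.

\bibitem{CM} G. Ciraolo and F. Maggi, On the shape of compact hypersurfaces with almost-constant mean curvature, Comm. Pure Appl. Math. 70 (2017), 665--716.

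\bibitem{DKS} A. De Rosa, S. Kolasi\'nski and M. Santilli, Uniqueness of critical points of the anisotropic isoperimetric problem for finite perimeter sets, Arch. Ration. Mech. Anal. 238 (2020), 1157--1198.

\bibitem{DM} M. G. Delgadino and F. Maggi, Alexandrov's theorem revisited, Anal. PDE 12 (2019), 1613--1642.

\bibitem{DMMN} M. G. Delgadino, F. Maggi, C. Mihaila and R. Neumayer, Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals, Arch. Ration. Mech. Anal. 230 (2018), 1131--1177.

\bibitem{DFM} A. Diana, N. Fusco and C. Mantegazza, Stability for the surface diffusion flow, arXiv:2304.04011.

\bibitem{EMS} J. Escher, U. F. Mayer and G. Simonett, The surface diffusion flow for immersed hypersurfaces, SIAM J. Math. Anal. 29 (1998), 1419--1433.

\bibitem{HS} D. Hug and M. Santilli, Curvature measures and soap bubbles beyond convexity, Adv. Math. 411 (2022).

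\bibitem{JN} V. Julin and J. Niinikoski, Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow in 3D, Anal. PDE 16 (2023), 679--710.

\bibitem{LSS} J. LeCrone, Y. Shao and G. Simonett, The surface diffusion and the Willmore flow for uniformly regular hypersurfaces, Discrete Contin. Dyn. Syst. Ser. S 13 (2020); arXiv:1901.00208.

\bibitem{LY} P. Li and S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, Invent. Math. 69 (1982), 269--291.

\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MN} F. C. Marques and A. Neves, Min-max theory and the Willmore conjecture, Ann. of Math. 179 (2014), 683--782.

\bibitem{MS00} U. F. Mayer and G. Simonett, Self-intersections for the surface diffusion and the volume-preserving mean curvature flow, Differential Integral Equations 13 (2000), 1189--1199.

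\bibitem{MS} J. H. Michael and L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{MR} S. Montiel and A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in \emph{Differential geometry}, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 279--296.

\bibitem{MSS} L. Mugnai, C. Seis and E. Spadaro, Global solutions to the volume-preserving mean-curvature flow, Calc. Var. Partial Differential Equations 55 (2016), Art. 18.

\bibitem{Mul} W. W. Mullins, Theory of thermal grooving, J. Appl. Phys. 28 (1957), 333--339.

\bibitem{Nic} F. A. Nichols, On the spheroidization of rod-shaped particles of finite length, J. Mater. Sci. 11 (1976), 1077--1082.

\bibitem{NM} F. A. Nichols and W. W. Mullins, Morphological changes of a surface of revolution due to capillarity-induced surface diffusion, J. Appl. Phys. 36 (1965), 1826--1835.

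\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{W12} G. Wheeler, Surface diffusion flow near spheres, Calc. Var. Partial Differential Equations 44 (2012), 131--151; arXiv:1205.5861.

\bibitem{W22} G. Wheeler, Convergence for global curve diffusion flows, Math. Eng. 4 (2022).

\bibitem{W26} G. Wheeler, Pinchoff by surface diffusion, arXiv:2608.21882.

\bibitem{Wh} B. White, The size of the singular set in mean curvature flow of mean-convex sets, J. Amer. Math. Soc. 13 (2000), 665--695.

\end{thebibliography}

\end{document}
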